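\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\newcommand{\bga}{\boldsymbol\gamma}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Is}{\operatorname{Is}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\perm}{\mathfrak S}

\begin{document}

\title{Homology of the families of Galois covers and moments of Artin $L$-functions}
\author{Claude}
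\date{Autonomous unpublished manuscript}

\begin{abstract}
The cohomology of a family of Galois covers of the line gives representations of subgroups of the braid group. For double covers one obtains the symplectic representation. For every finite Galois group we prove that the homology with coefficients in the associated irreducible local systems, with a bounded number of columns, vanishes in a linear range. We deduce the conjectured asymptotic formula, with a power saving, for each moment of the Artin $L$-functions in these families over $\F_q(t)$, when $q$ is fixed and large in terms of the moment. This applies in particular to the zeta functions of the $\perm_d$-fields of any degree $d$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a nontrivial finite group. We study the family of connected Galois covers $\Sigma\to\mathbb P^1$ with group $G$ that are branched over $n$ points of $\C$, are unbranched at $\infty$, and have a marked point over $\infty$. The base of the family is a Hurwitz space. Each of its components $\cH$ is a classifying space for a subgroup of finite index in the braid group $\Br_n$. A nontrivial irreducible representation $\rho$ of $G$ gives a local system
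$$\V=(H^1(\Sigma;\C)\otimes\rho)^G$$
on $\cH$, whose rank we call $D$. Its structure group is $\mathrm{Sp}_D$, $\mathrm O_D$ or $\mathrm{GL}_D$ according to whether $\rho$ is real, quaternionic or not self-dual. The irreducible representations of this group give local systems $\V_\lambda$, indexed by Young diagrams. Those with at most $r$ columns are the summands of $\bigwedge(\V^{\oplus r})$, and they occur in the cohomology of the $r$-th power of the Jacobian of $\Sigma$.

Our purpose is to control the groups $H_*(\cH;\V_\lambda)$ when $\lambda$ grows with $n$, and to compute from this the moments of the $L$-functions of the family.

For $G=\Z/2$ we have the family of hyperelliptic curves. The homology with coefficients in $H_1(\Sigma)$ was computed rationally in \cite{Ch} and integrally, for odd $n$, by Callegaro and Salvetti \cite{CS}, who raised the question of higher powers of this representation. The stable rational homology for all $\lambda$ was found in \cite{BDPW}, and a stable range independent of $\lambda$ in \cite{MPPR}. These two papers prove the moment conjecture of \cite{CFKRS} for quadratic $L$-functions over $\F_q(t)$ with $q$ large. An extension to cyclic groups is announced in \cite{DIPP}. The proof in \cite{MPPR} needs the monodromy group to be a known arithmetic group, in order to apply Borel's vanishing theorem.

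For general $G$ the stable homology with constant coefficients was computed by Landesman and Levy \cite{LL1,LL2}, following \cite{EVW}. This counts the fields of the family, but does not control their $L$-functions on the critical line. We know of no nonabelian $G$ for which the moments of every order had been computed. See \cite{SST} for the difficulty of the first moment of cubic number fields.

Let $m(\cH)$ be the largest $m$ such that the conjugacy classes occurring at $m$ or more branch points generate $G$. If only one class occurs then $m(\cH)=n$. If $\lambda$ has columns of lengths $k_j$, put $\|\lambda\|=\max_j\min(k_j,D-k_j)$. In the symplectic case this is the number of rows. We prove three theorems.

\begin{thm}[see Theorem \ref{thm:vanishing}]\label{thm:A}
For every $G$ and $r$ there is a constant $C$ such that, for all $\cH$, all $\rho$ and all $\lambda$ with at most $r$ columns,
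$$H_i(\cH;\V_\lambda)=0\qquad\text{if}\quad \min(m(\cH),\|\lambda\|)\ge C(i+1).$$
\end{thm}

For even $n$, let $\mathcal F_d(n)$ be the set of isomorphism classes of extensions $K/\F_q(t)$ of degree $d$ with Galois group $\perm_d$, split at $\infty$, whose discriminant has degree $n$. Put $L(s,K)=\zeta_K(s)/\zeta_{\F_q(t)}(s)$.

\begin{thm}[see Theorem \ref{thm:Sd}]\label{thm:B}
For $d\ge2$ and $r\ge1$ there are $q_0$ and $\delta>0$ such that, for every $q\ge q_0$ prime to $d!$,
$$\frac1{|\mathcal F_d(n)|}\sum_{K\in\mathcal F_d(n)}L(\tfrac12,K)^r=Q_{d,r,q}(n)+O(q^{-\delta n})\qquad(n\to\infty),$$
where $Q_{d,r,q}$ is the polynomial of degree $r(r+1)/2$ given by the recipe of \cite{CFKRS}.
\end{thm}

For general $G$ we write $\Lambda(x,\rho)=L(s,\rho,K)$ with $x=q^{1/2-s}$. We denote by $w$ the root number and by $\langle\,\cdot\,\rangle$ the average over the family. For $J\subset\{1,\dots,r\}$, the point $x^J$ is obtained from $(x_1,\dots,x_r)$ by inverting the coordinates in $J$.

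\begin{thm}[see Theorem \ref{thm:moments}]\label{thm:C}
For every $G$, $r$ and $\eta>0$ there are $q_0$ and $\delta>0$ with the following property. Let $q\ge q_0$ be prime to $|G|$. Let $\cH$ be a geometric component defined over $\F_q$, with $n$ large, in which each conjugacy class that occurs does so at least $\eta n$ times. Averaging over $\cH(\F_q)$ we have, for all $\rho$, all $b\in\Z$ and $|x_j|=1$,
\begin{equation}\label{eq:recipe}
\Big\langle w^b\prod_{j=1}^r\Lambda(x_j,\rho)\Big\rangle=\sum_{J\subset\{1,\dots,r\}}\langle w^{b+|J|}\rangle\,\cZ_J(x^J)\prod_{j\in J}x_j^D+O(q^{-\delta n}),
\end{equation}
where $\cZ_J$ is the Euler product \eqref{eq:euler}. The poles of the summands cancel.
\end{thm}

The case $r=2k$, $b=-k$ gives the mean of $|L(\frac12,\rho,K)|^{2k}$. As in \cite{BDPW,MPPR}, the bound $q_0$ depends on $r$. Unlike the hyperelliptic range of \cite{MPPR}, our constant $C$ also depends on $r$. We say nothing about torsion.

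The proof has three ingredients.

First, we show that the vanishing of the homology can be tested in degree zero, on the coinvariants of large connected subcovers (Theorem \ref{thm:detection}). We work with the Salvetti complex, viewed as a differential graded algebra as in \cite{ETW}. The Koszul complex that we use comes from \cite{EVW}, and the idea of descent to a simpler algebra comes from \cite{MPPR,LL1}. Vanishing theorems in the case where all coinvariants eventually vanish are in \cite{ES}. Our Lemma \ref{lem:support} is an algebraic counterpart, with twisted coefficients, of a localization argument of \cite{LL1}.

Second, we compute the Zariski closure of the monodromy when $m(\cH)$ is large (Proposition \ref{prop:mono}). This is a special case, with a bound depending on $G$, of a conjecture in \cite{LLS}; for groups with trivial Schur multiplier compare \cite{Ja}. We produce unipotent radicals, in the spirit of \cite{Ve,GLLM}. No arithmeticity is needed.

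Third, we obtain the contribution of small $\lambda$ from the theorems of \cite{LL1,LL2}. The passage from local systems to moments uses Howe duality, as in \cite{BDPW}.

\section{Notation and first definitions}

Vector spaces and homology groups are complex unless we say otherwise. We put $N=2|G|$.

\subsection{Tuples}
The group $\Br_n$ acts on the sequences of $n$ elements of any group: $\sigma_i$ acts on the entries $i,i+1$ by $(x,y)\mapsto(xyx^{-1},x)$. A \emph{tuple} is a sequence $\bg$ of nontrivial elements of $G$. We write $\sim$ for braid equivalence, $\Gamma_\bg$ for the stabilizer of $\bg$, and $(g)^N$ for a constant tuple. The components $\cH$ correspond to the orbits of generating tuples with product $1$. We define $m(\bg)$ like $m(\cH)$. A local system on $\cH$ is a $\Br_n$-module $W=\bigoplus_\bg W_\bg$ graded by the orbit, and $H_*(\cH;W)=H_*(\Br_n;W)$.

The following facts are standard.

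\begin{lem}\label{lem:moves}
\textup{(a)} Let $\alpha$ be a word in the entries of $\bh$. There is a braid $\tau_\alpha$, which moves $\bb$ as one block, that in any group takes $\bb\bh$ to $(\alpha\bb\alpha^{-1})\bh$ whenever $\bb$ has product $1$.

\textup{(b)} If $\bg$ generates $G$ and has more than $N|G|$ entries conjugate to $g$, then $\bg\sim(g)^N\bh$ with $\bh$ generating.
\end{lem}

\begin{proof}
A block with product $1$ can cross an entry $h$ in two ways. One changes nothing and the other conjugates the block by $h^{\pm1}$. This gives (a). In (b) some conjugate $g'$ of $g$ occurs $N+1$ times. Moving these entries to the front we get $(g')^N\bh$, where $\bh$ contains $g'$ and so generates. Now apply (a).
\end{proof}

Hence, if $\bg$ generates and $m(\bg)$ is large, then
\begin{equation}\label{eq:split}
\bg\sim\bb\bh,\quad\text{where $\bb$ and $\bh$ generate and $\bb$ consists of at most $|G|$ blocks $(g)^N$.}
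\end{equation}

\subsection{Cocycles}
Let $E$ be a finite dimensional representation of $G$. Put $E_g=(1-g)E$ and $Z_E(\bg)=\bigoplus_iE_{g_i}$. We regard $v\in Z_E(\bg)$ as the sequence of elements $(v_i,g_i)$ of $E\rtimes G$, or as a cocycle on a free group. Then $Z_E$ is a local system, and over adjacent entries $g,h$ a generator acts by
\begin{equation}\label{eq:sigma}
(v,v')\mapsto\big(gv'+(1-ghg^{-1})v,\ v\big).
\end{equation}
The maps
$$\partial:E\to Z_E,\quad \partial e=((1-g_i)e)_i,\qquad \mu:Z_E\to E,\quad \mu v=\sum_ig_1\cdots g_{i-1}v_i$$
are braid invariant, and $\mu\partial=1-g_1\cdots g_n$.

Write $Z=Z_\rho$. On a component $\cH$ the map $\partial$ is injective, $\mu$ is surjective, and $\V$ is the parabolic cohomology $\ker\mu/\partial\rho$. So $D=\sum_i\dim\rho_{g_i}-2\dim\rho\ge m(\cH)-2\dim\rho$.

\begin{lem}\label{lem:form}
On $\cH$ there is an invariant perfect pairing $\beta:Z_\rho\times Z_{\rho^*}\to\C$ with $\beta(\partial e,v')=(e,\mu v')$ and $\beta(v,\partial e')=-(\mu v,e')$. If $\rho$ is real (resp.\ quaternionic), $Z$ has an invariant nondegenerate alternating (resp.\ symmetric) form for which $(\partial\rho)^\perp=\ker\mu$.
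\end{lem}

\begin{proof}
Write $v_j=(1-g_j)a_j$ and put
$$\beta(v,v')=\sum_{i<j}(g_1\cdots g_{i-1}v_i,\ g_1\cdots g_{j-1}v'_j)+\sum_j(a_j,v'_j).$$
This pairing is block triangular with perfect diagonal blocks. The two identities are telescoping sums.

A generator preserves $\mu$ and the product on the two entries it moves, so we may check invariance for $n=2$. Put $h=g_1g_2g_1^{-1}$ and $a=v_1+g_1a_2$. The new first entry of $v$ is $(1-h)a$, so the new value of $\beta$ is
$$((1-h)a,hv_1')+(a,g_1v_2'+(1-h)v_1')+(a_1,v_1')=(a,g_1v_2')+(a_1,v_1')=\beta(v,v').$$

Suppose that $\rho$ has an $\epsilon$-symmetric invariant form. Since $(1-g)^{-1}+(1-g^{-1})^{-1}=1$ on $\rho_g$, we have $\beta(v,v')+\epsilon\beta(v',v)=(\mu v,\mu v')$. So the form $\beta(v,v')-\frac12(\mu v,\mu v')=\beta(v-\frac12\partial\mu v,v')$ is $(-\epsilon)$-symmetric. It is nondegenerate because $(\partial\mu)^2=0$.
\end{proof}

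\subsection{Classical groups}
Let $W$ be a space of dimension $D\ge5$ with a symplectic form, an orthogonal form, or no form. We write $\Is(W)$ for its automorphism group and $\mathfrak s(W)$ for the simple Lie algebra $\mathfrak{sp}(W)$, $\mathfrak{so}(W)$ or $\mathfrak{sl}(W)$. The irreducible summands of $\bigwedge(W^{\oplus r})$ are the modules $W_\lambda$ whose columns $k_1\ge\dots\ge k_r\ge0$ satisfy, respectively, $2k_1\le D$, $k_1+k_2\le D$ or $k_1\le D$. We need three classical facts (see \cite{Ho}).
\begin{enumerate}
\item[(R1)] Twisting by the determinant preserves $\|\lambda\|$. Two modules $W_\lambda$ with a common $\mathfrak s(W)$-constituent differ by a power of the determinant.
\item[(R2)] Let $\Is(W')\subset\Is(W)$ be the standard subgroup attached to a summand $W'$ of codimension $t$. If $W'_\lambda$ occurs in $W_\nu$, then each column of $\lambda$ is obtained from that of $\nu$ by removing at most $t$ boxes. In particular $\big|\|\lambda\|-\|\nu\|\big|\le t$.
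\item[(R3)] (Skew Howe duality.) For $\Theta\in\Is(W)$,
$$\prod_{j=1}^r\det(1+x_j\Theta)=(x_1\cdots x_r)^{D/2}\sum_\lambda\chi_\lambda(\Theta)\,\chi^\vee_\lambda(x).$$
Here $\chi_\lambda$ is the character of $W_\lambda$, and $\chi_\lambda^\vee$ is the irreducible character of $\mathfrak{sp}_{2r}$, $\mathfrak{so}_{2r}$ or $\mathfrak{gl}_r$ with extreme weight $(k_j-D/2)_j$.
\end{enumerate}

\section{Monodromy}

\begin{prop}\label{prop:mono}
Let $\bg$ be a generating tuple with product $1$, and suppose that $m(\bg)$ is large in terms of $G$. Then the Zariski closure of $\Gamma_\bg$ in $\Is(\V)$ has Lie algebra $\mathfrak s(\V)$.
\end{prop}

\begin{proof}
Call this Lie algebra $\mathfrak h$. It is semisimple by \cite[4.2.9]{De1}, so it lies in $\mathfrak s(\V)$. By \eqref{eq:split} we may assume that $\bg=\bb\bh$, where both parts generate and have product $1$. We write elements of $Z$ as pairs $(v,v')\in Z(\bb)\oplus Z(\bh)$. Let $U\subset U'\subset\V$ be the classes of the pairs $(\partial e,\partial e')$ and of the pairs with $\mu v=\mu v'=0$. Then
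$$U\simeq\rho,\qquad M:=U'/U=\V(\bb)\oplus\V(\bh)\ne0,\qquad \V/U'\simeq\rho,$$
and the formula for $\beta$ shows that this flag is dual to the corresponding flag for $\rho^*$.

The stabilizer of the flag in $\mathfrak s(\V)$ is a proper parabolic subalgebra $\mathfrak p$. Let $\mathfrak n$ be its nilradical. If $\rho$ is self-dual, then $\mathfrak n/[\mathfrak n,\mathfrak n]=\operatorname{Hom}(M,\rho)$. Otherwise $\mathfrak n/[\mathfrak n,\mathfrak n]$ is the sum of this space and of the same space for $\rho^*$.

Let $F_0$ be the kernel of the map to $G$ from the free group on the entries of $\bh$. For $\alpha\in F_0$ the braid $\tau_\alpha$ lies in $\Gamma_\bg$. In $\rho\rtimes G$ it conjugates the first block by a translation, so it preserves $\mu v$ and acts trivially on $\V/U'$. By Lemma \ref{lem:moves}(a), applied in $\rho\rtimes G$, it acts on $U'$ by
$$(v,v')\mapsto(v+\partial(v'(\alpha)),\,v').$$
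So $\tau_\alpha\in\exp\mathfrak n$, and its component in $\operatorname{Hom}(M,\rho)$ is $v'\mapsto v'(\alpha)$.

Restriction of cocycles embeds $\V(\bh)$ in $\operatorname{Hom}_G(H_1(F_0),\rho)$. By Schur's lemma the evaluations at the elements $\alpha$ therefore span $\operatorname{Hom}(\V(\bh),\rho)$. If $\rho\not\simeq\rho^*$, they span the direct sum of this space and the one for $\rho^*$. The same holds with $\bb$ and $\bh$ exchanged. Hence $\mathfrak h\cap\mathfrak n$ maps onto $\mathfrak n/[\mathfrak n,\mathfrak n]$, and so $\mathfrak n\subset\mathfrak h$.

For the Killing form of $\mathfrak s(\V)$ we have $\mathfrak h\cap\mathfrak h^\perp=0$ and $\mathfrak h^\perp\subset\mathfrak n^\perp=\mathfrak p$. So $[\mathfrak n,\mathfrak h^\perp]\subset\mathfrak n\cap\mathfrak h^\perp=0$. In a simple Lie algebra the centralizer of $\mathfrak n$ is contained in $\mathfrak n$. Thus $\mathfrak h^\perp=0$.
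\end{proof}

In particular, in the self-dual cases, the form on $\V$ given by Lemma \ref{lem:form} is a multiple of the cup product.

\section{The algebra of coinvariants}

In this section and the next we fix $E$, and constants depend only on $G$ and $E$. Put
$$A=\bigoplus_{g\ne1}A_g,\qquad A_g=\textstyle\bigwedge E_g .$$
An element of $A_g$ is a \emph{letter} with \emph{label} $g$. The space $A^{\otimes n}=\bigoplus_\bg\bigwedge Z_E(\bg)$ of words of length $n$ is a $\Br_n$-module.

Let $R$ be the sum over $n$ of the Salvetti complexes of $\Br_n$ with coefficients in $A^{\otimes n}$ (see \cite{Sa,ETW}). We call $n$ the \emph{weight}. Under juxtaposition $R$ is a differential graded algebra. It is freely generated by the spaces $A^{\otimes k}$, $k\ge1$, placed in degree $k-1$. The differential of a generator is the signed sum of its braided unshuffles into two words. We have
$$H_*(R)=\bigoplus_nH_*(\Br_n;A^{\otimes n}),\qquad S:=H_0(R)=\bigoplus_n(A^{\otimes n})_{\Br_n}.$$
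These spaces are also graded by the \emph{multiweight}, that is the number of labels in each conjugacy class. They decompose further according to the subgroup generated by the labels. We write $S=\bigoplus_{H\le G}S_H$, and note that $S_G$ is an ideal.

The braid $\sigma_{a,b}$ that exchanges two blocks of lengths $a$ and $b$ acts on cocycles by $(v,v')\mapsto(\gamma v'+\partial\mu v,v)$, where $\gamma$ is the product of the labels of the first block. Choose a basis $e_i$ of $E$. For a set $I$ of indices, let $\partial_I$ be the exterior product with the vectors $\partial e_i$, $i\in I$, and let $\iota_I$ be the contraction with the forms $e_i^*\mu$, $i\in I$. These operators commute with the braid groups. On exterior algebras we get
\begin{equation}\label{eq:block}
\sigma_{a,b}(y\otimes y')=\sum_I\pm\,\partial_I(\gamma y')\otimes\iota_Iy .
\end{equation}
The sign for $I=\emptyset$ is $+$ if $y$ or $y'$ has even exterior degree.

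\begin{lem}\label{lem:central}
Let $L\subset E_g$ be a $g$-stable subspace, let $x\in A_g$ span $\det L$, and let $u=x^N\in S$. Then $\partial_Iu=\iota_Iu=0$ for $I\ne\emptyset$. The element $u$ is central in $H_*(R)$, and $(u-\gamma u)y=0$ for every letter $y$ with label $\gamma$.
\end{lem}

\begin{proof}
The subspace $L^N$ of $Z_0=Z_E((g)^N)$ is stable, so $\Br_N$ acts on $x^{\otimes N}$ by a character. If this character is nontrivial then $u=0$. Otherwise the maps $v\mapsto v\wedge x^{\otimes N}$ and $\phi\mapsto\iota_\phi x^{\otimes N}$, with values in $S$, factor through the coinvariants of $Z_0$ and of $Z_0^*$.

By \eqref{eq:sigma}, $\sigma_i-1$ sends $(v,v')$ to $(g(v'-v),v-v')$. So the images of the $\sigma_i-1$ span $\ker\mu$, and the invariants of $Z_0$ are $\partial E$. Since $\mu\partial=1-g^N=0$, both $\partial e$ and $e^*\mu$ vanish in the coinvariants. This proves the first claim.

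Conjugation by $\sigma_{a,b}$ acts trivially on the homology of $\Br_{a+b}$. So \eqref{eq:block} gives $uy=yu$ for all $y\in H_*(R)$, and $yu=(\gamma u)y$ for a letter $y$ with label $\gamma$.
\end{proof}

For each $g$ choose an eigenbasis of $E_g$, and let $x_I\in A_g$ be the exterior monomials in this basis. Let $P$ be the polynomial ring with one variable $u_x$ for each element $x$ of the finite $G$-set generated by all these monomials. By Lemma \ref{lem:central}, $u_x\mapsto x^N$ defines a $G$-equivariant map from $P$ to the center of $H_*(R)$.

\begin{lem}\label{lem:finite}
The algebra $S$ is a finitely generated $P$-module.
\end{lem}

\begin{proof}
Fix $g$, and order the monomials of $A_g$ by a total order that refines inclusion. By \eqref{eq:block} we have in $S$
$$x_Ix_J=\sum_{K\subset I\setminus J}a_K\,x_{J\cup K}\,x_{I\setminus K},\qquad a_\emptyset\ne0 .$$
If $J<I$, this expresses $x_Jx_I$ through lexicographically larger words. So the products of letters of $A_g$ are spanned by nonincreasing words. A long nonincreasing word contains some $x_I^N$. Every long tuple is equivalent to one that begins with a long constant block. Hence $S/P_+S$ is finite dimensional.
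\end{proof}

\section{A first vanishing theorem}

\subsection{Koszul complexes}
Since $R$ is free as an algebra, it has the usual bimodule resolution of length one. So the derived tensor product of a right module $X$ and a left module $Y$ is a complex of the form
$$X\boxtimes Y=\bigoplus_{k\ge0}X\otimes A^{\otimes k}\otimes Y,$$
with $A^{\otimes k}$ in degree $k$. This construction is exact in each variable, it is associative on bimodules, and $R$ is a unit for it up to natural quasi-isomorphism. If $X$ and $Y$ are $S$-modules, the differential is $\sum_{l=1}^k(-1)^{l-1}(d'_l-d''_l)$. Here $d'_l$ brings the $l$-th letter to the front by $\sigma_{l-1,1}$ and multiplies it into $X$, and $d''_l$ brings it to the end by $\sigma_{1,k-l}$ and multiplies it into $Y$. For a subgroup $H$ we write $\boxtimes_H$ for the same construction with labels in $H$ only.

\begin{lem}\label{lem:balanced}
For $S$-modules $X$ and $Y$, the operator $u_x\otimes1-1\otimes u_x$ is nilpotent on each $H_i(X\boxtimes Y)$. The same holds for $\boxtimes_H$ if the label of $x$ lies in $H$.
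\end{lem}

\begin{proof}
There is a natural first quadrant spectral sequence from $\operatorname{Tor}^{H_*(R)}(X,Y)$ to $H_*(X\boxtimes Y)$. The operator vanishes on the $\operatorname{Tor}$ groups because $u_x$ is central. For the second claim replace $G$ by $H$.
\end{proof}

We will use local cohomology in the following way. Let $\mathfrak a\subset P$ be a monomial ideal, and let $\check C_{\mathfrak a}$ be the extended \v Cech complex, which is bounded and flat and computes $H^*_{\mathfrak a}$. If each homology group of a complex $M$ is killed by a power of $\mathfrak a$, then $\check C_{\mathfrak a}\otimes_PM\to M$ is a quasi-isomorphism.

Put $\cC_j=\C\boxtimes S\boxtimes\dots\boxtimes S$, with $j$ factors $S$.

\begin{lem}\label{lem:cells}
There is a constant $C_1$ such that $H_i(\cC_j)$ vanishes in weights greater than $i+jC_1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:balanced}, $H_i(\cC_1)$ is killed by a power of $P_+$. So it has a finite filtration by subquotients of the spaces $A^{\otimes(i+t)}\otimes H^t_{P_+}(S)$, with $0\le t\le\dim P$. By Lemma \ref{lem:finite} the weights of $H^t_{P_+}(S)$ are bounded above. This is the case $j=1$. Filtering $\cC_j=\cC_{j-1}\boxtimes S$ by the weight of the first factor gives the graded complex $\cC_{j-1}\otimes\cC_1$, and we conclude by induction.
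\end{proof}

\subsection{The connected part}
Let $\cX_j=S\boxtimes\dots\boxtimes S$, with $j+1$ factors separated by $j$ words. Let $\cX_j'$ be the quotient in which the first factor is replaced by $S/S_G$. Let $\cY_j\subset\cX_j'$ be spanned by the terms whose labels, taken all together, generate $G$. These are complexes of finitely generated $P^{\otimes(j+1)}$-modules. As a complex of vector spaces $\cY_j$ is a direct summand of $\cX'_j$, so $H_*(\cY_j)$ is a submodule of $H_*(\cX_j')$.

Fix conjugacy classes $c_1,\dots,c_s$ that generate $G$. Let $\mathfrak a_l\subset P$ be generated by the variables with label in $c_l$, and put $\mathfrak b=\mathfrak a_1\cap\dots\cap\mathfrak a_s$.

\begin{lem}\label{lem:support}
Each $H_i(\cY_j)$ is killed by a power of $\mathfrak b$, acting through the first factor.
\end{lem}

\begin{proof}
Filter $\cX'_j$ by the total length of all words but one and apply Lemma \ref{lem:balanced}. This shows that $H_i(\cX_j')$ is supported on the diagonal of $(\operatorname{Spec}P)^{j+1}$. So it is enough to prove that $H_*(\cY_j)$ vanishes after localization at $(p,\dots,p)$, for each closed point $p\notin V(\mathfrak b)$ with $S_p\ne0$. Let $H$ be the stabilizer of $p$ in $G$.

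Suppose that $H=G$. For each $g\in c_1\cup\dots\cup c_s$ some variable with label $g$ is nonzero at $p$. The product of these variables maps into $S_G$, so it kills $S/S_G$. Thus the localized complex is zero.

Suppose now that $H\ne G$. Call a letter \emph{inner} if its label is in $H$, and \emph{outer} otherwise. For $\gamma\notin H$ some $u_x-u_{\gamma x}$ is nonzero at $p$. So by Lemma \ref{lem:central} the outer letters vanish in $S_p$. In particular the set $T=\{x:u_x(p)\ne0\}$ consists of inner letters. Moreover,
\begin{equation}\label{eq:separate}
\text{for each $\gamma\notin H$ there is $x\in T$ with $u_{\gamma x}(p)\ne u_x(p)$.}
\end{equation}
Otherwise $\gamma$ would permute $T$, hence also its complement, and would fix $p$.

Without changing the localization, we may divide each of the $j+1$ factors by the ideal of outer letters. Now only inner letters can leave a word. So the differential preserves the set of those words that contain an outer letter, and the complex splits accordingly. The image of $\cY_j$ lies in the summands where this set is nonempty. It is therefore enough to show that each of these summands becomes acyclic after localization.

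In such a summand choose one word that contains an outer letter, and write it as
$$a\;v\;a'\;b.$$
Here $a$ and $a'$ consist of inner letters, $v$ is outer, and $b$ is empty or begins with an outer letter. Filter by the number of letters, in all the $j$ words, that are not in $a'$. Removing $v$ gives zero on either side, because $v$ is still outer when it leaves the word. Removing a letter of $a$, of $b$ or of another word lowers the filtration. Removing a letter of $a'$ preserves the filtration and the labels of $av$. So the graded complex is a sum of shifts of complexes
$$(X\otimes A')\boxtimes_H(A''\otimes Y).$$
Here $X$ and $Y$ collect everything on the left and on the right of the chosen word. The space $A'$ is spanned by the words $av$ with given labels, and $A''$ by the words $b$ of a given length. An inner letter acts by crossing $A'$ or $A''$ and then multiplying into $X$ or $Y$. These are module structures by the braid relations.

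The product $\gamma$ of the labels of $A'$ is not in $H$. Choose $x$ as in \eqref{eq:separate}. By \eqref{eq:block} and Lemma \ref{lem:central}, $u_x$ acts on $X\otimes A'$ as $u_{\gamma x}$ acts on $X$, and it acts on $A''\otimes Y$ as $u_x$ acts on $Y$. By Lemma \ref{lem:balanced}, $u_{\gamma x}\otimes1-1\otimes u_x$ is nilpotent on each homology group. But this element is invertible at $(p,\dots,p)$.
\end{proof}

\begin{lem}\label{lem:connected}
There is a constant $C_2$ such that $H_i(\cY_j)$ vanishes in every multiweight in which each of $c_1,\dots,c_s$ occurs at least $i+(j+1)C_2$ times.
\end{lem}

\begin{proof}
Let $M$ be a finitely generated multigraded $P$-module. Then $H^*_{\mathfrak b}(M)$ vanishes in the multiweights whose entries for $c_1,\dots,c_s$ are all large. Indeed, a finite free resolution reduces this to $M=P$. The Mayer--Vietoris sequence then reduces it to the ideals $\sum_{l\in L}\mathfrak a_l$, for which the local cohomology of $P$ has negative $c_l$-weight for $l\in L$.

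Filter $\cY_j$ by the weight of what follows the first factor. The graded complex is $\bigoplus_{K\le G}M_K\otimes\cC_{j,K}$. Here $\cC_{j,K}$ is the summand of $\cC_j$ whose labels generate $K$, and $M_K\subset S/S_G$ is the sum of the $S_H$ with $\langle H,K\rangle=G$. The $M_K$ are finitely many finitely generated $P$-modules, independent of $j$. By Lemma \ref{lem:support} we may tensor with $\check C_{\mathfrak b}$. So $H_i(\cY_j)$ vanishes in a given multiweight if all the spaces $H^t_{\mathfrak b}(M_K)\otimes H_{i+t}(\cC_j)$ do. Now apply Lemma \ref{lem:cells}.
\end{proof}

\begin{thm}\label{thm:detection}
There is a constant $C_3$ with the following property. Let $W$ be a direct summand of the local system $\bigwedge Z_E$ on a component $\cH$ with $m(\cH)\ge C_3(i+1)$. Suppose that $H_0(\Gamma_{\bg'};W_{\bg'\bg''})=0$ for every tuple $\bg'\bg''$ of $\cH$ such that $\bg'$ generates $G$ and $\bg''$ has length at most $C_3(i+1)$. Then $H_i(\cH;W)=0$.
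\end{thm}

\begin{proof}
Let $e$ be a projection of $\bigwedge Z_E$ onto $W$, extended by zero to an endomorphism of $A^{\otimes n}$. It commutes with $\Br_n$ and preserves labels. In weight $n$, the terms of a $\boxtimes$-product of copies of $R$ and $S$ are sums of coinvariants of $A^{\otimes n}$ under standard parabolic subgroups. The differentials and the natural maps between such products are given by elements of $\Z[\Br_n]$. So $e$ acts on all these complexes, compatibly with the maps. We must prove that $H_i(eR)=0$.

Let $I$ be the kernel of $R\to S$. Since $H_0(I)=0$, we have $H_i(I^{\boxtimes(i+1)})=0$. The $(i+1)$-st power of the map $R\to S$ gives an exact sequence
$$0\to I^{\boxtimes(i+1)}\to R^{\boxtimes(i+1)}\to Q^0\to\dots\to Q^i\to0,$$
where $Q^j$ is quasi-isomorphic to a sum of copies of $\cX_j$. So it is enough to show that $H_{i+j}(e\cX_j)=0$ for $0\le j\le i$.

Consider the exact sequence
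$$0\to e(S_G\boxtimes S\boxtimes\dots\boxtimes S)\to e\cX_j\to e\cY_j\to0 .$$
If $C_3$ is large, Lemma \ref{lem:connected} gives $H_{i+j}(e\cY_j)=0$; there are only finitely many choices of $c_1,\dots,c_s$. Filter the first complex by the weight of its first factor. The graded pieces are $e\big(S_G(n-k)\otimes\cC_j(k)\big)$, where the parentheses indicate weights. If $k>2i+iC_1$, such a piece has no homology in degree $i+j$, by Lemma \ref{lem:cells}. If $k\le2i+iC_1$, its terms are quotients of sums of the groups $H_0(\Gamma_{\bg'};W_{\bg'\bg''})$, with $\bg'$ generating and $\bg''$ of length $k$. These vanish by hypothesis.
\end{proof}

\section{Vanishing for the irreducible local systems}

We now take $E=\rho^{\oplus r}$. By Lemma \ref{lem:form} the monodromy of $Z$ lies in a classical group $\Is(Z)$ of the same type as $\Is(\V)$. So $\bigwedge Z_E$ is a direct sum of local systems $Z_\nu$, where $\nu$ has at most $r$ columns.

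\begin{prop}\label{prop:Z}
There is a constant $C_4$ such that $H_i(\cH;Z_\nu)=0$ if $\min(m(\cH),\|\nu\|)\ge C_4(i+1)$.
\end{prop}

\begin{proof}
Let $\bg'\bg''$ be as in Theorem \ref{thm:detection}. If $C_4$ is large then so is $m(\bg')$. Apply \eqref{eq:split} to $\bg'$, and then continue to split off blocks $(g)^N$. We get $\bg'\sim\bg_1\bg_2$, where $\bg_1$ generates and has product $1$, and $\bg_2$ has length at most $N|G|$. We may assume that $\bg'=\bg_1\bg_2$.

The only nontrivial composition factor of $Z$ under $\Gamma_{\bg_1}$ is $\V(\bg_1)$. Its codimension $t$ is at most $(C_3(i+1)+N|G|+2)\dim\rho$. By Proposition \ref{prop:mono} and Levi's theorem, the Lie algebra of the Zariski closure of $\Gamma_{\bg_1}$ in $\Is(Z)$ contains a copy of $\mathfrak s(\V(\bg_1))$. Under this copy $Z$ is the direct sum of $\V(\bg_1)$ and a trivial module, and the sum is orthogonal if there is a form. So the copy is standard.

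If $Z_\nu$ has nonzero coinvariants under $\Gamma_{\bg'}$, then it has an invariant vector under this Lie algebra. By (R1) and (R2) this forces $\|\nu\|\le t$, which is excluded for large $C_4$. So Theorem \ref{thm:detection} applies.
\end{proof}

The system $\V_\lambda$ is in general only a subquotient of $\bigwedge Z_E$, so one more step is needed.

\begin{thm}\label{thm:vanishing}
There is $C=C(G,r)$ such that $H_i(\cH;\V_\lambda)=0$ if $\lambda$ has at most $r$ columns and $\min(m(\cH),\|\lambda\|)\ge C(i+1)$.
\end{thm}

\begin{proof}
Put $t=2\dim\rho$. The monodromy of $Z$ is trivial on $\partial\rho$ and on $Z/\ker\mu$. So it lies in the semidirect product of $\Is(\V)$ with a unipotent group. By (R2), $Z_\nu$ is an iterated extension of systems $\V_\kappa$ with $\big|\|\kappa\|-\|\nu\|\big|\le t$. By (R1) and Proposition \ref{prop:mono},
$$\operatorname{Hom}(Z_\nu,Z_{\nu'})=0\ \text{ if }\|\nu'\|>\|\nu\|+2t,\qquad \operatorname{Hom}(Z_\nu,\V_\lambda)=0\ \text{ if }\|\lambda\|>\|\nu\|+t .$$

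Since $\mu\partial=0$, the operators $\partial_I$ and $\iota_I$ make $\bigwedge Z_E$ a module over the exterior algebra on $E\oplus E^*$. Splitting the flag $\partial E\subset\ker\mu\subset Z_E$ in a fiber shows that this module is free. Its quotient by the augmentation ideal is $\bigwedge(\V^{\oplus r})\otimes\det E$, and $\det E$ is a constant system. So a free resolution of $\C$ gives a resolution $F_\bullet\to\bigwedge(\V^{\oplus r})$ in which each $F_j$ is a finite sum of copies of $\bigwedge Z_E$.

Let $F_j'\subset F_j$ be the sum of the summands $Z_\nu$ with $\|\nu\|<\|\lambda\|-2t(j+1)$. By the vanishing above, $F'_\bullet$ is a subcomplex and it maps to zero in $\V_\lambda$. So the surjection
$$H_i(\cH;F_\bullet)=H_i\big(\cH;\textstyle\bigwedge(\V^{\oplus r})\big)\to H_i(\cH;\V_\lambda)$$
factors through $H_i(\cH;F_\bullet/F'_\bullet)$. For $C\ge C_4+2t$, Proposition \ref{prop:Z} gives $H_{i-j}(\cH;F_j/F_j')=0$ for all $j\le i$. So this last group is zero.
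\end{proof}

\section{Covers with marked points}

We collect here what we need with constant coefficients. Let $X$ be a finite rack with components $X_1,\dots,X_v$. Its Hurwitz space $\mathrm{CHur}^X$ is built from the sequences that generate $X$, and $n_l$ denotes the number of entries in $X_l$. The rack $X/X_1$ is the set of orbits of $X$ under the action of $X_1$.

\begin{thm}[{\cite[Thm.~1.4.1]{LL1}, \cite[Thm.~1.4.6]{LL2}}]\label{thm:LL}
There are constants $I$ and $J$, depending only on $|X_1|$ and on the largest order of an element of $X_1$ acting on $X$, such that for $n_1>Ii+J$ the following hold.
\begin{enumerate}
\item[(a)] Appending an element of $X_1$ is an isomorphism on $H_i(\mathrm{CHur}^X;\Z)$.
\item[(b)] The map from a component of $\mathrm{CHur}^X$ to its image in $\mathrm{CHur}^{X/X_1}$ is an isomorphism on $H_i(-;\mathbb Q)$.
\end{enumerate}
\end{thm}

For $\bga=(\gamma_1,\dots,\gamma_z)\in G^z$, let $Y(\bga)$ be the space of covers in $\cH$ together with points $y_1,\dots,y_z\in\Sigma$. We require that the $y_l$ lie over distinct points $a_l\in\C$ and that $y_l$ has canonical inertia generator $\gamma_l$. Let $B(\bga)$ be the colored configuration space that records the points $a_l$, and the other branch points with their conjugacy classes. Then $Y(\bga)\to B(\bga)$ is a finite covering. We assume that these spaces are nonempty.

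\begin{prop}\label{prop:marked}
There is $C_5=C_5(G)$ with the following property. Suppose that either
\begin{enumerate}
\item[(i)] each class that occurs in $\cH$ occurs at least $C_5(i+1)+z$ times, or
\item[(ii)] $G=\perm_d$ and the transpositions occur at least $C_5(i+1)+z$ times.
\end{enumerate}
Then $Y(\bga)$ is connected and $H_i(Y(\bga))\simeq H_i(B(\bga))$. In case \textup{(i)}, if $(\det\V)^b$ is nontrivial on $\cH$, then $H_i(Y(\bga);(\det\V)^b)=0$. In case \textup{(ii)}, $\cH$ is determined by its multiweight.
\end{prop}

\begin{proof}
Let $c$ be the union of the classes of the unmarked branch points, and put $X=c\sqcup\bigsqcup_lG/\langle\gamma_l\rangle$. Give the coset $x\langle\gamma_l\rangle$ the label $x\gamma_lx^{-1}$. Then $X$ is a rack, in which each element acts through its label. Record each $y_l$ by the sheets of the cover that meet at it. This identifies $Y(\bga)$ with the part of $\mathrm{CHur}^X$ where each $G/\langle\gamma_l\rangle$ occurs once and the nontrivial labels form a tuple of $\cH$.

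Call \emph{large} the classes in $c$ in case (i), and the class of transpositions in case (ii). They generate $G$. So dividing $X$ by them in turn gives the trivial rack, whose Hurwitz space is $B(\bga)$. By Theorem \ref{thm:LL}(b), each component of $Y(\bga)$ has the same $H_i$ as $B(\bga)$. The constants do not depend on $z$.

To prove connectedness, write a sequence as $\bg'x_1\cdots x_k$, where $\bg'$ consists of the unmarked entries in large classes, and the components of $x_1,\dots,x_k$ come in a prescribed order. The moves of Lemma \ref{lem:moves} allow us to assume that $\bg'$ generates $G$. They also allow us to make the last entry of $\bg'$ any element $g$ of a large class, while the other entries of $\bg'$ still generate. Carrying this entry once around $x_1\cdots x_l$ replaces $x_1,\dots,x_l$ by $gx_1,\dots,gx_l$. By descending induction on $l$ we can give each $x_l$ a prescribed value in its $G$-orbit.

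It remains to compare two sequences with the same tail and with heads $\bg'$ and $\bh'$. In case (i), $\bg'$ and $\bh'$ become equivalent after we append the labels of the tail. So they are equivalent, by Theorem \ref{thm:LL}(a) with $i=0$. In case (ii) they are generating tuples of transpositions with the same length and product. Append the same transpositions to both, so that the product becomes $1$. They are then equivalent by the theorem of Clebsch and Hurwitz, and we cancel as before. For $z=0$ this also proves the last claim.

Finally we treat the determinant, by passing to a larger rack (compare \cite{SW}). We have $\det\V\simeq\det Z=\bigotimes_l\det\rho_{g_l}$. Put $d_g=\dim\rho_g$. By \eqref{eq:sigma}, a generator acts on $\det\rho_g\otimes\det\rho_h$ by
\begin{equation}\label{eq:det}
v\otimes v'\mapsto(-1)^{d_gd_h}\,gv'\otimes v .
\end{equation}
Let $\widetilde G\subset G\times\{\pm1\}$ be generated by the pairs $(g,(-1)^{d_g})$ with $g\in c$. Consider the pairs $(x,v)$, where $x\in X$ has label $h$ and $v$ spans $\det\rho_h$. The group $\widetilde G$ acts on them by $(g,\epsilon)(x,v)=(gx,\epsilon^{d_h}gv)$. Choose one orbit over each component of $X$. The union $\widetilde X$ of these orbits is a finite rack, in which $(x,v)$ acts through $(h,(-1)^{d_h})$.

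Lift a sequence of $Y(\bga)$ to $\widetilde X$. Its labels generate a subgroup of $\widetilde G$ that maps onto $G$. This subgroup contains all the conjugates of its elements, so it is $\widetilde G$. Thus the lift lies in a component $\widetilde Y$ of $\mathrm{CHur}^{\widetilde X}$, and $H_i(\widetilde Y)\simeq H_i(B(\bga))$ as before. By \eqref{eq:det}, $\det\V$ is trivial on $\widetilde Y$.

Suppose that $(\det\V)^b$ is nontrivial on $\cH$. By Theorem \ref{thm:LL}(a), the map $H_1(\Gamma_{\bg'};\Z)\to H_1(\cH;\Z)$ is onto, and it factors through $Y(\bga)$. So $(\det\V)^b$ is nontrivial on $Y(\bga)$. Hence $H_i(Y(\bga))\oplus H_i(Y(\bga);(\det\V)^b)$ is a summand of $H_i(\widetilde Y)$, and the second term must vanish.
\end{proof}

The lines $(\det\rho_g)^{\otimes N}$ have a $G$-invariant family of generators. So \eqref{eq:det} also shows that $(\det\V)^N$ is always trivial.

\section{Moments of $L$-functions}

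\subsection{The families and the Euler products}
Let $q$ be prime to $|G|$. The Hurwitz space is a finite \'etale cover of the configuration space over $\Z[1/|G|]$ (see \cite[\S11]{LWZ}). Its $\F_q$-points are the $G$-extensions $K/\F_q(t)$ that are split at $\infty$, with a chosen place over $\infty$.

Let $\Theta\in\Is(\V)$ be the Frobenius divided by $\sqrt q$. After exchanging $\rho$ and $\rho^*$ in the definition of $\V$ if necessary, we have $\Lambda(x,\rho)=\det(1-x\Theta)$. With $w=\det(-\Theta)$, the functional equation is
\begin{equation}\label{eq:fe}
\Lambda(x,\rho)=w\,x^D\Lambda(x^{-1},\rho^*).
\end{equation}
We have $w=1$ for real $\rho$ and $w=\pm1$ for quaternionic $\rho$.

We treat two kinds of families together. In both $D$ is constant.
\begin{enumerate}
\item[(I)] The family is $\cH(\F_q)$, with $\cH$ as in Theorem \ref{thm:C}. Put $\wt(1)=0$. For $g\ne1$ put $\wt(g)=1$ if the class of $g$ occurs, and $\wt(g)=\infty$ otherwise.
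\item[(II)] Here $G=\perm_d$, $\rho$ is the standard representation and $\wt(g)=\dim\rho_g$. The family consists of all points for which the weights of the branch points add up to a given even number $n$.
\end{enumerate}

At a finite place $\wp$ an extension has an inertia generator $g$ and a Frobenius $h$, with $hgh^{-1}=g^{|\wp|}$. Let $\nu_\wp$ be the probability measure on such pairs that is proportional to $|\wp|^{-\wt(g)}$. Let $\nu_\infty$ be the point mass at $(1,1)$. Given $J$, put $\rho_j=\rho^*$ for $j\in J$ and $\rho_j=\rho$ otherwise, and define
\begin{equation}\label{eq:euler}
\cZ_J(x)=\prod_\wp\int\prod_{j=1}^r\det\big(1-(x_j/\sqrt q)^{\deg\wp}\,h\ \big|\ \rho_j^{\,g}\big)^{-1}\,d\nu_\wp(g,h),
\end{equation}
where $\rho_j^{\,g}$ is the space of $g$-invariants.

Put $y_j=(x_j/\sqrt q)^{\deg\wp}$. By Molien's formula, the factor at a finite place is
$$1+\sum_{i\le j}\kappa_{ij}y_iy_j+O(|y|^3+|y|/|\wp|),$$
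where $\kappa_{ij}=\dim(\rho_i\otimes\rho_j)^G$ for $i<j$ and $\kappa_{ii}=\dim(\operatorname{Sym}^2\rho_i)^G$. The product of $1-y_iy_j$ over the finite places is $1-x_ix_j$. So
\begin{equation}\label{eq:poles}
\cZ_J=\cA_J/\Delta_J,\qquad\Delta_J=\prod_{i\le j}(1-x_ix_j)^{\kappa_{ij}},
\end{equation}
where $\cA_J$ is holomorphic on $|x_j|\le q^{1/8}$ and is bounded there independently of $q$.

\subsection{Point counts}
From now on $q$ and $n$ are large, and constants depend only on $G$, $r$ and $\eta$. A quantity is \emph{negligible} if it is $O(C^nq^{-\delta n})$ for some constants $C$ and $\delta>0$.

Our spaces will be finite \'etale covers of configuration spaces, with lisse sheaves, and all of them lift to the Witt vectors of $\overline\F_q$. The ordered configuration space has a relative normal crossings compactification, and the sheaves are tame by Abhyankar's lemma. So components and cohomology are the same as over $\C$ (see \cite[\S7]{EVW}).

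Consider a sheaf of weight $0$ on a cover of the configuration space of $n'$ points. We have $H^{2n'-i}_c\simeq H_i$, and the Salvetti complex has at most $2^{n'}$ cells. By \cite{De2}, the groups with $i\ge i_0$ contribute to the trace formula at most
\begin{equation}\label{eq:deligne}
2^{n'}\cdot(\text{degree of the cover})\cdot(\text{rank})\cdot q^{\,n'-i_0/2}.
\end{equation}

A \emph{branch datum} is a configuration in $\overline\F_q$, colored by nontrivial conjugacy classes, that is fixed by Frobenius. Here Frobenius acts on inertia generators, and so on colors, by $g\mapsto g^{1/q}$. We require the multiweight of $\cH$ in case (I), and total weight $n$ in case (II).

\begin{lem}\label{lem:data}
The number of branch data is $\asymp q^n$. Fix at most $n$ finite places, and a geometric point over each. The proportion of branch data with prescribed colors (possibly trivial) at these points is the product of the $\nu_\wp$-probabilities that $g$ has the prescribed class, up to a negligible error.
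\end{lem}

\begin{proof}
In case (I) let $O$ run over the Frobenius orbits of the classes that occur. The generating function of the branch data is
$$\prod_\wp\Big(1+\sum_{O:\ |O|\text{ divides }\deg\wp}|O|\,t_O^{\deg\wp}\Big)=f(t)\prod_O\big(1-(qt_O)^{|O|}\big)^{-1}.$$
The last product is the product of the zeta functions of the affine lines over the fields $\F_{q^{|O|}}$. So $f$ is an Euler product with factors $1+O(|t|^{2\deg\wp})$. It is a series in the $t_O^{|O|}$, it is bounded on $|t_O|\le q^{-2/3}$, and $f(1/q)\asymp1$. Hence the coefficient that we need is $q^n(f(1/q)+O(q^{-\eta n/4}))$.

Prescribing a color at $\wp$ replaces the factor at $\wp$ by one monomial. This multiplies $f(1/q)$ by the stated probability, and the bound on $f$ by at most a constant. Case (II) is the same, with a single variable and the factors $\sum_{[g]}t^{\wt(g)\deg\wp}$, because only one class has weight $1$.
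\end{proof}

In case (II), the covers and branch data with fewer than $n/2$ transpositions have at most $3n/4$ branch points. There are $O(C^nq^{3n/4})$ of them, and they can be discarded in all the estimates below. Each remaining multiweight is realized by a generating tuple with product $1$, because $n$ is even. By Proposition \ref{prop:marked} it gives exactly one component $\cH$, which is therefore defined over $\F_q$. We argue on each of these components and then add.

\begin{prop}\label{prop:short}
The family has $\asymp q^n$ elements. There is $\varepsilon>0$ such that, for all $b$ and $J$, the coefficients of total degree at most $\varepsilon n$ of the power series
$$\Big\langle w^b\prod_j\Lambda(x_j,\rho_j)\Big\rangle-\langle w^b\rangle\,\cZ_J(x)$$
are negligible.
\end{prop}

\begin{proof}
The factor at $\infty$ is common to both terms, so we omit it. For $\bk\in\mathbb N^r\setminus\{0\}$ put $\tau_\bk(g)=\bigotimes_j\operatorname{Sym}^{k_j}(\rho_j^{\,g})$. Expand the Euler product. A coefficient of total degree $k\le\varepsilon n$ is then $q^{-k/2}$ times a sum of at most $C^k$ expressions
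$$T(K)=\sum_{(\mathfrak d_\bk)}\ \prod_\bk\prod_{\wp\mid\mathfrak d_\bk}\operatorname{tr}\big(h_\wp\mid\tau_\bk(g_\wp)\big).$$
Here the $\mathfrak d_\bk$ run over the pairwise coprime squarefree monic polynomials of given degrees $z_\bk$, where $\sum z_\bk|\bk|=k$.

Put $z=\sum z_\bk$, and attach the index $\bk$ to $z_\bk$ of $z$ marked points. Let $Y$ and $B$ be the disjoint unions of the $Y(\bga)$ and of the $B(\bga)$, for $\bga\in G^z$. The map $Y\to B$ is defined over $\F_q$, and it is equivariant for $\Pi=\prod_\bk G\wr\perm_{z_\bk}$. The tensor product of the spaces $\tau_\bk(\gamma_l)$ over the marked points is a $\Pi$-equivariant sheaf $\tau$ on $B$, constant on each $B(\bga)$.

If $F$ is the Frobenius map, then
$$\sum_Kw^b\,T(K)=\frac1{|\Pi|}\sum_{\pi\in\Pi}\ \sum_{y\in Y,\ \pi Fy=y}w^b\operatorname{tr}(\pi\mid\tau_y),$$
because there are $|\Pi|$ pairs $(\pi,y)$ over each $(K,(\mathfrak d_\bk))$. Let $T_B$ be the same sum for $B$, without the factor $w^b$. It is a sum over the branch data and over the $\mathfrak d_\bk$. In it each local trace is replaced by its mean over the pairs $(g,h)$ with $g$ in the class given by the branch datum.

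By the trace formula these sums are traces of Frobenius on the $\Pi$-invariant parts of the compactly supported cohomology of $Y$ and of $B$. Let $w_b$ be the constant value of $w^b$ if $(\det\V)^b$ is geometrically trivial on $\cH$, and put $w_b=0$ otherwise. By Proposition \ref{prop:marked} there is $\delta>0$, independent of $\varepsilon$ for small $\varepsilon$, such that the groups $H_i$ with $i<2\delta n$ contribute equally to $\sum_Kw^bT(K)$ and to $w_bT_B$.

To bound the other groups we apply \eqref{eq:deligne} on $Y/\Pi$ and $B/\Pi$. These are unions of covers of configuration spaces of $n'\le n+z$ points. A point of a fiber is determined by an element of $G^{n'}$ and by $n'$ vectors of $\mathbb N^r$ with total sum $k$. So the degrees are at most $C^n$. The ranks are at most $(\dim\rho)^k$. Hence
$$\sum_Kw^b\,T(K)=w_bT_B+O(C^nq^{\,n+z-\delta n}).$$

For $z=0$ this formula and Lemma \ref{lem:data} give the size of the family, and show that $\langle w^b\rangle-w_b$ is negligible. In general we apply Lemma \ref{lem:data} to each of the at most $q^z$ choices of the $\mathfrak d_\bk$. After division by the size of the family, this turns $T_B$ into the corresponding term of the expansion of \eqref{eq:euler}. The total error is $q^z$ times a negligible quantity, and so it is negligible for small $\varepsilon$.
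\end{proof}

\begin{prop}\label{prop:long}
Fix $\varepsilon'>0$. If $\lambda$ has at most $r$ columns and $\|\lambda\|\ge\varepsilon'n$, then $\langle w^b\chi_\lambda(\Theta)\rangle$ is negligible.
\end{prop}

\begin{proof}
Since $w^N$ is a constant of modulus $1$, we may assume that $0\le b<N$. By (R1), $(\det\V)^b\otimes\V_\lambda=\V_{\lambda'}$, where $\|\lambda'\|=\|\lambda\|$ and $\lambda'$ has at most $r+N$ columns. Its rank is at most $2^{rD}$. Since $m(\cH)\gg n$, Theorem \ref{thm:vanishing} shows that its homology vanishes up to a degree proportional to $n$. Apply \eqref{eq:deligne} and divide by the size of the family.
\end{proof}

\subsection{Asymptotic formulas}

\begin{thm}\label{thm:moments}
Formula \eqref{eq:recipe} holds for the families \textup{(I)} and \textup{(II)}.
\end{thm}

\begin{proof}
Let $\Phi(x)$ be the left side of \eqref{eq:recipe}, and let $M=\sum_JM_J$ be the sum on the right. Put
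$$\Delta(x)=\Delta_\emptyset(x)\prod_{i<j}(x_i-x_j).$$
Up to a sign and a monomial, this is the Weyl denominator of the Lie algebra in (R3). As a Laurent polynomial it is divisible by each $\Delta_J(x^J)$. So by \eqref{eq:poles} each $\Delta M_J$ is holomorphic on $\Omega=\{\frac12<|x_j|<2\}$.

We first show that $\Delta(\Phi-M)$ is negligible on $\Omega$. Apply (R3) to $-\Theta$ and use the Weyl character formula. If the term of index $\lambda$ in $\Delta\Phi$ involves the monomial $x^{\mathbf a}$, then each $a_j$ is within $O(r)$ of some $k_l$ or of some $D-k_l$. Fix a small $\varepsilon'>0$. By Proposition \ref{prop:long}, the coefficient of $x^{\mathbf a}$ in $\Delta\Phi$ is negligible unless $\mathbf a$ is within $2\varepsilon'n$ of a vertex of the cube $[0,D]^r$. Since $D\gg n$, these $2^r$ regions are disjoint.

Consider the vertex with $a_j=D$ exactly for $j\in J$. Apply \eqref{eq:fe} to the factors with $j\in J$, and then Proposition \ref{prop:short} with $b+|J|$ in place of $b$. We find that near this vertex the coefficients of $\Delta\Phi$ and of $\Delta M_J$ differ by negligible amounts. The coefficients of $\cA_J$ of degree $k$ are $O(q^{-k/8})$, so the remaining terms of $\Delta M_J$ have a negligible sum on $\Omega$. This proves the claim.

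Next we show that $M$ is holomorphic on $\Omega$. It has at most simple poles, along the zeros of $\Delta$. It is symmetric in the variables. If $\rho$ is self-dual, then $D$ is even and $\cZ_J$ does not depend on $J$. In this case $(x_1\cdots x_r)^{-D/2}M$ is unchanged when we invert one variable ($\rho$ real, $w=1$) or two variables ($\rho$ quaternionic, $w^2=1$). So each component of $\Delta=0$ is fixed pointwise by a reflection that preserves the function, and there can be no simple pole along it.

Multiplication by $\Delta$ is injective with closed range on the holomorphic functions on $\Omega$. Hence the supremum of $|\Phi-M|$ on the unit torus is at most a constant times the supremum of $|\Delta(\Phi-M)|$ on $\Omega$. So it is $O(C^nq^{-\delta n})$, and this is $O(q^{-\delta n/2})$ for $q\ge C^{2/\delta}$.
\end{proof}

In family (II), $n$ is the degree of the discriminant of the associated field of degree $d$, and $D=n-2d+2$. Each field of $\mathcal F_d(n)$ corresponds to the same number of points. Write $\cA=\cA_\emptyset$.

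\begin{thm}\label{thm:Sd}
Theorem \ref{thm:B} holds with
$$Q_{d,r,q}(n)=\lim_{x\to(1,\dots,1)}\ \sum_{\epsilon\in\{\pm1\}^r}\frac{\cA(x_1^{\epsilon_1},\dots,x_r^{\epsilon_r})\prod_{\epsilon_j=-1}x_j^{D}}{\prod_{i\le j}(1-x_i^{\epsilon_i}x_j^{\epsilon_j})}.$$
This is a polynomial in $n$ with leading term
$$\cA(1,\dots,1)\prod_{j=1}^r\frac{j!}{(2j)!}\cdot n^{r(r+1)/2},\qquad\text{and}\quad\cA(1,\dots,1)>0.$$
\end{thm}

\begin{proof}
The asymptotic formula is Theorem \ref{thm:moments} at $x=(1,\dots,1)$. The value $M(1,\dots,1)$ is a constant multiple of a fixed derivative of $\Delta M$, so it is a polynomial in $D$.

If $\cA$ is replaced by $1$, the sum is, up to a monomial, Weyl's formula for the character of $\mathfrak{sp}_{2r}$ with highest weight $(D/2,\dots,D/2)$. The dimension of this module is asymptotic to $D^{r(r+1)/2}\prod_jj!/(2j)!$. For our $\cA$, write $M(1,\dots,1)$ as the mean of $M(e^{\alpha_1/D},\dots,e^{\alpha_r/D})$ over the torus $|\alpha_j|=j$, and let $D\to\infty$. This multiplies the leading term by $\cA(1,\dots,1)$. Finally, $\cA(1,\dots,1)$ is an absolutely convergent product of positive factors, because $\rho$ is real.
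\end{proof}

\begin{thebibliography}{CFKRS}

\bibitem[BDPW]{BDPW} J.~Bergstr\"om, A.~Diaconu, D.~Petersen, C.~Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.

\bibitem[CS]{CS} F.~Callegaro, M.~Salvetti, \emph{Homology of the family of hyperelliptic curves}, Israel J. Math. 230 (2019).

\bibitem[Ch]{Ch} W.~Chen, \emph{Homology of braid groups, the Burau representation, and points on superelliptic curves over finite fields}, Israel J. Math. 220 (2017).

\bibitem[CFKRS]{CFKRS} J.~B.~Conrey, D.~W.~Farmer, J.~P.~Keating, M.~O.~Rubinstein, N.~C.~Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).

\bibitem[De1]{De1} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[De2]{De2} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

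\bibitem[DIPP]{DIPP} A.~Diaconu, B.~Ion, V.~Pa\c sol, A.~A.~Popa, \emph{On the second moment and non-vanishing of central values of Hecke $L$-functions of $r$-th order characters}, arXiv:2607.27131.

\bibitem[ES]{ES} J.~Ellenberg, M.~Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.

\bibitem[ETW]{ETW} J.~Ellenberg, T.~Tran, C.~Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem[EVW]{EVW} J.~Ellenberg, A.~Venkatesh, C.~Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

\bibitem[GLLM]{GLLM} F.~Grunewald, M.~Larsen, A.~Lubotzky, J.~Malestein, \emph{Arithmetic quotients of the mapping class group}, Geom. Funct. Anal. 25 (2015).

\bibitem[Ho]{Ho} R.~Howe, \emph{Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond}, The Schur lectures, Israel Math. Conf. Proc. 8 (1995).

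\bibitem[Ja]{Ja} L.~Jain, \emph{Big mod $\ell$ monodromy for families of $G$ covers}, Ph.D. thesis, University of Wisconsin--Madison (2016).

\bibitem[LL1]{LL1} A.~Landesman, I.~Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem[LL2]{LL2} A.~Landesman, I.~Levy, \emph{The stable homology of Hurwitz modules and applications}, arXiv:2510.02068.

\bibitem[LLS]{LLS} A.~Landesman, D.~Litt, W.~Sawin, \emph{Big monodromy for higher Prym representations}, arXiv:2401.13906.

\bibitem[LWZ]{LWZ} Y.~Liu, M.~M.~Wood, D.~Zureick-Brown, \emph{A predicted distribution for Galois groups of maximal unramified extensions}, Invent. Math. 237 (2024).

\bibitem[MPPR]{MPPR} J.~Miller, P.~Patzt, D.~Petersen, O.~Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem[Sa]{Sa} M.~Salvetti, \emph{The homotopy type of Artin groups}, Math. Res. Lett. 1 (1994).

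\bibitem[SW]{SW} W.~Sawin, M.~M.~Wood, \emph{Distributions of unramified extensions of global fields}, arXiv:2602.21032.

\bibitem[SST]{SST} A.~Shankar, A.~S\"odergren, N.~Templier, \emph{Central values of zeta functions of non-Galois cubic fields}, arXiv:2107.10900.

\bibitem[Ve]{Ve} T.~N.~Venkataramana, \emph{Image of the Burau representation at $d$-th roots of unity}, Ann. of Math. 179 (2014).

\end{thebibliography}

\end{document}
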